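\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Tab}{\mathcal{T}}
\newcommand{\OO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hopcroft's Problem Beyond Log Shaving:\\ How to Store Many Range Searching Tables in One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For over thirty years, work on low-dimensional hyperplane range searching has changed the classical bounds only by polylogarithmic factors. We show that for inputs with $O(\log n)$-bit integer coordinates, these bounds can be beaten by a factor of $n^{\Omega(1/\log\log n)}$ in every constant dimension $d\ge3$. Specifically:
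\begin{itemize}
\item The incidences between $n$ points and $n$ hyperplanes (Hopcroft's problem) can be counted in $n^{2d/(d+1)-\Omega(1/\log\log n)}$ expected time. The previous bound, by Chan and Zheng, was $O(n^{2d/(d+1)})$.
\item With $O(m)$ space and preprocessing time, for any $n^{1+\eps}\le m\le n^{d-\eps}$, the points on a query hyperplane can be counted in $n^{1-\Omega(1/\log\log n)}/m^{1/d}$ time. Partition trees and cuttings give $n/m^{1/d}$, up to logarithmic factors.
\item The same trade-off holds for range counting with query simplices of any dimension less than $d$, such as triangles in 3D.
\end{itemize}
The main idea is to store only the sum of many lookup tables, and to cancel the unwanted summands at query time. No fast matrix multiplication is used.
\end{abstract}

\section{Introduction}

\paragraph{Hopcroft's problem.}
Given $n$ points and $n$ hyperplanes in a constant dimension $d$, \emph{Hopcroft's problem} asks whether some point lies on some hyperplane or, more generally, how many such incidences there are. It is the standard test case for nonorthogonal range searching. In 1993, Chazelle~\cite{Chazelle93} and Matou\v sek~\cite{Matousek93} obtained running times close to $n^{2d/(d+1)}$. Chan and Zheng~\cite{CZ22} later removed the last iterated-logarithmic factor and reached $O(n^{2d/(d+1)})$. The exponent $2d/(d+1)$ is where geometric divide-and-conquer balances, so a substantially faster algorithm seems to need a different kind of idea.

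\begin{quote}\em
Can Hopcroft's problem in a low dimension, say $d=3$, be solved faster than $n^{2d/(d+1)}$ by more than a polylogarithmic factor?
\end{quote}

We show that it can, in every dimension $d\ge3$, when the coordinates are integers of magnitude $n^{O(1)}$. Our Las Vegas algorithm takes $O(n^{2d/(d+1)-c/\log\log n})$ expected time for a constant $c>0$. The saving exceeds every power of $\log n$, and also $2^{(\log n)^{1-\gamma}}$ for every fixed $\gamma>0$.

\paragraph{Hyperplane range searching.}
In the online version, we preprocess $n$ points so as to count those on a query hyperplane, or to sum their weights from a commutative group. This is a special case of simplex range searching, for which $m$ space gives query time about $n/m^{1/d}$~\cite{CSW92,Matousek92,Matousek93,Chan12}. Chan and Zheng~\cite{CZ23} removed nearly all the extra factors from this trade-off, and gained further polylogarithmic factors at its two ends. They also record the common belief that the trade-off is essentially optimal. For hyperplane queries, Erickson~\cite{Erickson00} proved that both ends are optimal up to polylogarithmic factors in his partition graph model.

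\begin{quote}\em
Between the two ends, is $n/m^{1/d}$ optimal for hyperplane queries up to polylogarithmic factors?
\end{quote}

For integer inputs and $d\ge3$, it is not. We obtain query time $O(n^{1-c/\log\log n}/m^{1/d})$ for all $n^{1+\eps}\le m\le n^{d-\eps}$, with $O(m)$ space and expected preprocessing time. The algorithm for Hopcroft's problem follows from this.

\paragraph{Flat simplex range searching.}
Call a simplex in $\R^d$ \emph{flat} if it has at most $d$ vertices. Our trade-off extends to all flat query simplices. For example, with $O(n^{3/2})$ space we can count the points on a query triangle in 3D in $O(n^{1/2-c/\log\log n})$ time.

Table~\ref{tab} lists the results. The savings are $n^{o(1)}$, so we do not improve the limiting exponents. Our method also does not cover the plane, real coordinates, or full-dimensional simplices.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}\hline
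Problem & Space & Time & Ref.\\\hline
Hopcroft's problem & & $n^{2d/(d+1)}2^{O(\log^*n)}$ & \cite{Matousek93}\\
 & & $n^{2d/(d+1)}$ & \cite{CZ22}\\
 & & $n^{2d/(d+1)-c/\log\log n}$ & new\\\hline
hyperplane or flat simplex & $m$ & $(n/m^{1/d})\log^{d+1}n$ & \cite{Matousek93}\\
counting (or group) query & $m(\log\log n)^{O(1)}$ & $n/m^{1/d}$ & \cite{CZ23}\\
 & $m$ & $n^{1-c/\log\log n}/m^{1/d}$ & new\\\hline
\end{tabular}
\caption{The new bounds are for $d\ge3$, integer coordinates of magnitude $n^{O(1)}$, and $n^{1+\eps}\le m\le n^{d-\eps}$. The earlier bounds also hold for real coordinates.}
\label{tab}
\end{table}

\paragraph{Techniques.}
An incidence remains an incidence modulo every prime, and a prime can serve as a filter in two ways. We can group the points by residue and let a query visit the residues on its hyperplane, as in a partition tree. Or we can tabulate over all residues of the query, as in a cutting tree. With $k$ primes there are $2^k$ ways to assign these roles, and they all give tables of the same shape. We exploit this freedom as follows.

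\begin{quote}\em
Give different point sets different assignments of roles, and store only the sum of their tables.
\end{quote}

Consider $d=3$, two primes near $q$, and two random sets of $q^4$ points. Each set has a $q^3\times q^3$ table. For the first set, a row stands for a plane modulo the first prime, and a column for a point modulo the second. For the second set, rows stand for points and columns for planes. A query to the first set reads $q^2$ entries of one row, which form a plane. The second set affects that row through only about $q$ of its points, and each of them affects a line in that plane. The query can therefore fetch these $q$ points and subtract their contributions.

With $k=\Theta(\log n/\log\log n)$ primes we can add up $F=2^{\Omega(k)}$ tables in this way. Two obstacles remain.
\begin{itemize}
\item Subtracting $F-1$ tables one at a time multiplies the query time by $F$, which costs more than the space we save. However, a finite projective plane has only as many lines as points. Contributions from different tables therefore start to coincide before they are fully expanded, and can be merged. This reduces the overhead to a small power of $F$ (Section~\ref{sec:tables}).
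\item A product of many small primes is a poor hash modulus for worst-case inputs. We show that any excess of false positives can be charged to overfull residue classes of points, or to rare residue classes of queries. In both cases the classical structures are fast enough to make up for it (Section~\ref{sec:hyper}).
\end{itemize}

Cancelling unwanted summands with side information is the idea behind index coding~\cite{BK06} and the coded caching scheme of Maddah-Ali and Niesen~\cite{MN14}, which inspired our construction. The merging step is a sparse relative of Yates's algorithm~\cite{Yates37}. Reducing integer inner products modulo primes is standard (e.g., \cite{CW19}); see~\cite{WY14,AL25} for Hopcroft's problem over finite rings. Our test for false positives is the sum-of-squares test from string matching~\cite{CC07}. The extension to flat simplices (Section~\ref{sec:flat}) uses Chan and Zheng's observation~\cite{CZ23} that vertical sides lead to a cheaper $(d-1)$-dimensional problem.

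The closest recent results concern set disjointness and set intersection. Alman and Vassilevska Williams~\cite{AV26} beat the standard bounds for the former with a new algorithm for thin matrix products. The preprint~\cite{SI26} beats the standard trade-off for the latter by sharing storage among many intersections. We use neither result.

\section{Storing Many Tables in One}\label{sec:tables}

This section is about arrays indexed by finite projective spaces. Point sets enter in Section~\ref{sec:hyper}.

\subsection{Preliminaries}\label{sec:primes}

Fix constants $d\ge3$ and $0<\eps<1/2$, and let $n$ be sufficiently large. All point coordinates and hyperplane coefficients are integers of magnitude $n^{O(1)}$. The $\OO$ notation suppresses powers of $\log n$. Hidden constants may depend on $d$, $\eps$, and the exponent bounding the coordinates. We work in the RAM model of~\cite{CZ23}, with $\Theta(\log n)$-bit integer words. Real arithmetic occurs only inside the classical structures quoted in Section~\ref{sec:known}. Weights are only added and subtracted.

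Let $L=\lceil\log_2 n\rceil$ and $C=40d^2$. The interval $[L^C,2L^C]$ contains $\Omega(L^C/\log L)$ primes. By cutting it into $L$ equal pieces, we find an integer $q\in[L^C,2L^C]$ such that $[q,(1+1/L)q]$ contains at least $2q/L^2$ primes. Set
\[
j=\left\lfloor\frac{\eps\log n}{512\,d^3\log q}\right\rfloor,\qquad
k=256j,\qquad P=q^k,\qquad B=q^j,\qquad F=2^j .
\]
Then $k\le L$, $P\le n^{\eps/(2d^3)}$, $F\le\sqrt B$, and $F=n^{\Theta(1/\log\log n)}$.

Draw $q_1,\ldots,q_k$ at random, without replacement, from the primes in $[q,(1+1/L)q]$. A nonzero integer $a$ of magnitude $n^{O(1)}$ has at most $L$ prime factors in this interval, so
\begin{equation}\label{eq:div}
\Pr[\,q_r\text{ divides }a\mid q_1,\ldots,q_{r-1}\,]\ \le\ L^3/q .
\end{equation}

For a prime $\pi$, let $\PP_\pi$ be the set of nonzero vectors of $\mathbb F_\pi^{d+1}$ up to scaling. Write $u\perp v$ if $\ip uv=0$, and let $u^\perp=\{v:u\perp v\}$. Put
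\[
\Omega_r=\PP_{q_r},\qquad \Omega=\Omega_1\times\cdots\times\Omega_k .
\]
For $y,h\in\Omega$, write $y\perp h$ if $y_r\perp h_r$ for every $r$. The space $\Omega_r$ has $N_r=q_r^d+\cdots+1$ elements, and each $u^\perp$ in it has $H_r=q_r^{d-1}+\cdots+1$ elements. Because $k\le L$, every $I\subseteq[k]$ satisfies
\[
\prod_{r\in I}N_r=\Theta(q^{d|I|})
\qquad\text{and}\qquad
\prod_{r\in I}H_r=\Theta(q^{(d-1)|I|}).
\]
In particular, $|\Omega|=\Theta(P^d)$.

\begin{observation}\label{obs:family}
In $n^{o(1)}$ time we can find a family $\FF$ of $F$ subsets of $[k]$, each of size $j$, such that any two share at most $j/4$ elements.
\end{observation}
\begin{proof}
Split $[k]$ into $j$ blocks of size $256$, and consider the $256^j$ sets with one element in each block. Each of them shares more than $j/4$ elements with at most $2^j256^{3j/4}$ of these sets. A greedy choice thus yields at least $256^{j/4}/2^j=2^j$ sets.
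\end{proof}

\subsection{Summing boxes}

Let $Y=Y_1\times\cdots\times Y_k$, where each $|Y_r|$ is $\log^{O(1)}n$. For each $r$, let $\A_r$ be a possibly empty family of at most $|Y_r|+1$ subsets of $Y_r$, each of size at least $q$. A \emph{box} is a product set whose $r$-th side is either a singleton or a member of $\A_r$. Its \emph{volume} is its cardinality. The next lemma adds up many boxes in much less time than their total volume.

\begin{lemma}\label{lem:box}
Given $a$ weighted boxes of total volume $\Sigma$, we can compute the total weight of the boxes containing $z$, for all $z\in Y$, in $\OO(a+\Sigma/F+F^{1/C}|Y|)$ time.
\end{lemma}
\begin{proof}
Define the \emph{rank} of a box as its number of non-singleton sides. For $i=k,k-1,\ldots,1$, do the following. Sort the boxes of rank $i$ and merge identical ones, adding their weights. Then split each of them, along its first non-singleton side, into boxes of rank $i-1$ with the same weight. At the end only singletons remain, and we add them into an array indexed by $Y$.

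A box has a description of size $\OO(1)$ and splits into $\OO(1)$ boxes. It therefore suffices to bound the number $a_i$ of rank-$i$ boxes left after merging. The total volume never increases, so $a_i\le\Sigma/q^i$. The boxes are distinct, and $|\A_r|\le(1+1/q)|Y_r|$, so also
\[
a_i\ \le\ \binom ki(1+1/q)^i\,|Y|\ =\ O(k^i|Y|).
\]
If $q^i\ge F$, the first bound gives $a_i\le\Sigma/F$. Otherwise $k^i\le q^{i/C}\le F^{1/C}$, and the second bound gives $a_i=O(F^{1/C}|Y|)$.
\end{proof}

\subsection{Recovering one table from the sum}

\begin{definition}\label{def:table}
Let $S\in\FF$. For $y,z\in\Omega$, write $y\to_S z$ if $y_r\perp z_r$ for all $r\in S$ and $y_r=z_r$ for all $r\notin S$. For a function $x$ from $\Omega$ to a commutative group, its \emph{$S$-table} is
\[
(\Tab_Sx)(z)=\sum_{y\,\to_S\,z}x(y)\qquad(z\in\Omega).
\]
The \emph{$S$-window} of $h\in\Omega$ is
\[
V_S(h)=\{z\in\Omega:\ z_r=h_r\text{ for }r\in S,\ \ z_r\perp h_r\text{ for }r\notin S\}.
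\]
\end{definition}

A window has size $\Theta(V)$, where $V=(P/B)^{d-1}$. If $y\perp h$, then $y\to_Sz$ holds for exactly one $z\in V_S(h)$; otherwise it holds for none. Over all of $\Omega$, each $y$ contributes to $\Theta(B^{d-1})$ table entries, and each entry has $\Theta(B^{d-1})$ possible contributors.

The following lemma stores $FR$ tables in the space of $R$ tables.

\begin{lemma}[Superposition Lemma]\label{lem:super}
Fix the primes. Suppose that for each $S\in\FF$ we are given functions $x_{S,i}$, $i\in\Z_R$, as lists of nonzero values, with $O(RP^d/B^{d-1})$ such values in total for each $S$. There is a randomized data structure with $\OO(RP^d)$ space and $\OO(RP^dF^{1/C})$ preprocessing time that, given $(S,i,h)$, returns all entries of $\Tab_Sx_{S,i}$ in $V_S(h)$ in $\OO(VF^{1/C})$ expected time.
\end{lemma}
\begin{proof}
\emph{Randomization.}
Independently for each $S$, shift the index $i$ by a random element of $\Z_R$, and move the $r$-th coordinate of $\Omega$ by a random invertible matrix $M_{S,r}$ over $\mathbb F_{q_r}$. A query is translated by shifting $i$ and replacing $h_r$ with $M_{S,r}^{-\top}h_r$. This preserves orthogonality, so the new window contains the old values under a known renaming. From now on we refer to the transformed functions and queries.

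Condition on the random choices for the queried set $S$, so that $i$ and $h$ are fixed. The transformations act transitively on $\Z_R\times\Omega$. Hence, for every $T\ne S$ and $y\in\Omega$,
\begin{equation}\label{eq:sparse}
\Pr[\,x_{T,i}(y)\ne0\,]=O(B^{-(d-1)}).
\end{equation}

\emph{Preprocessing.}
For each $i$ we store the single array
\[
Z_i=\sum_{T\in\FF}\Tab_Tx_{T,i}.
\]
We also store the nonzero values of each $x_{T,i}$, in lists indexed by $(y_r)_{r\notin T}$. The arrays take $O(RP^d)$ space. The lists take $\OO(FRP^d/B^{d-1})=\OO(RP^d)$ space.

To compute $Z_i$, apply Lemma~\ref{lem:box} with $Y=\Omega$ and $\A_r=\{u^\perp:u\in\Omega_r\}$. Each nonzero value $x_{T,i}(y)$ is the weight of the box $\{z:y\to_Tz\}$. Over all $i$ there are $O(RP^d)$ boxes, of total volume $O(FRP^d)$. The preprocessing bound follows.

\emph{Query.}
We read $Z_i$ on $V_S(h)$, and must subtract $\sum_{T\ne S}\Tab_Tx_{T,i}$. For $T\ne S$ and $y\in\Omega$, the set $\{z\in V_S(h):y\to_Tz\}$ is empty unless
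\begin{equation}\label{eq:cond}
y_r=h_r\ \text{ for }r\in S\setminus T,\qquad
y_r\perp h_r\ \text{ for }r\in S\cap T\text{ and for }r\notin S\cup T .
\end{equation}
When \eqref{eq:cond} holds, it is the product set with sides
\[
\{h_r\}\ \ (r\in S),\qquad \{y_r\}\ \ (r\notin S\cup T),\qquad h_r^\perp\cap y_r^\perp\ \ (r\in T\setminus S).
\]

To find the nonzero values satisfying \eqref{eq:cond}, we scan the lists whose index is consistent with it. Since $|T\setminus S|\ge3j/4$ and $d\ge3$, the number of these lists is
\[
\prod_{r\notin S\cup T}H_r\ =\ O\big(V/q^{(d-1)|T\setminus S|}\big)\ =\ O(V/B^{3/2}).
\]
Each list covers $O(B^d)$ positions, so by \eqref{eq:sparse} its expected length is $O(B)$. Over all $T$, the scans take $\OO(FV/\sqrt B)=\OO(V)$ expected time.

Now apply Lemma~\ref{lem:box} with $Y=V_S(h)$. For $r\in S$ take $\A_r=\emptyset$. For $r\notin S$, let $\A_r$ consist of the projective space $h_r^\perp$ and all of its hyperplanes. These are $H_r+1$ sets, each of size at least $q^{d-2}\ge q$. The product sets above are thus boxes. By \eqref{eq:sparse}, each $z\in V_S(h)$ lies in an expected $O(1)$ boxes for each $T$, so $\E[\Sigma]=O(FV)$. The lemma computes the sum to be subtracted in $\OO(VF^{1/C})$ expected time.
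\end{proof}

\section{Hyperplane Range Searching and Hopcroft's Problem}\label{sec:hyper}

A \emph{hyperplane query} asks for the total weight of the input points on a given hyperplane. We represent a point by a vector $p\in\Z^{d+1}$ with last coordinate $1$, and a hyperplane by a vector $\ell\in\Z^{d+1}$ whose entries have greatest common divisor $1$. Thus $p$ lies on $\ell$ iff $\ip p\ell=0$. Both vectors have residues in every $\PP_\pi$, and the residues are orthogonal iff $\pi$ divides $\ip p\ell$. We write $\bar p,\bar\ell\in\Omega$ for the tuples of residues modulo $q_1,\ldots,q_k$.

\subsection{Preliminaries}\label{sec:known}

We need three known results. We call the data structure in the first one the \emph{classical structure}.

\begin{lemma}[\cite{Matousek93,Chan12}]\label{lem:classical}
For $a$ weighted points in a constant dimension $d'$ and any $m\ge a$, simplex and hyperplane queries can be answered in $\OO(1+a/m^{1/d'})$ time, with $\OO(m)$ space and expected preprocessing time.
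\end{lemma}

A hyperplane \emph{crosses} a set if it meets the set but does not contain it.

\begin{theorem}[Partition Theorem~\cite{Matousek92}]\label{thm:partition}
For a constant $t$, a set of $a\gg t$ points in a constant dimension $d'\ge2$ can be split in $O(a)$ time into subsets of size $\Theta(a/t)$, each enclosed in a relatively open simplex, so that every hyperplane crosses $O(t^{1-1/d'})$ of the simplices. The constants in the size and crossing bounds do not depend on $t$.
\end{theorem}

\begin{lemma}[Partition trees~\cite{Matousek92,Chan12}]\label{lem:tree}
For any $b\le n$, a set of $n$ weighted points in $\R^d$ can be split in $\OO(n)$ time into $\OO(n/b)$ leaves of at most $b$ points each, so that a hyperplane query reduces, in $\OO((n/b)^{1-1/d})$ time, to the same query on $\OO((n/b)^{1-1/d})$ leaves.
\end{lemma}

It will help to first remove hyperplanes that contain very many points.

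\begin{observation}\label{obs:rich}
From a set of at most $b$ points we can remove $O(P^2)$ subsets, each contained in a hyperplane, so that w.h.p.\footnote{That is, with probability at least $1-n^{-a}$, for any prescribed constant $a$.} every hyperplane contains at most $b/P^2$ of the remaining points. This takes $\OO(bP^{2d})$ time.
\end{observation}
\begin{proof}
The ranges $\ell\setminus\Gamma$, where $\ell$ is a hyperplane and $\Gamma$ is a flat or empty, have bounded VC-dimension. So a random sample of size $\OO(P^2)$ w.h.p.\ hits every such range with more than $b/(2P^2)$ points~\cite{HW87}. Go through the flats spanned by at most $d$ sample points. Whenever one contains at least $b/(2P^2)$ remaining points, remove these points as a subset.

Given $\ell$, let $\Gamma$ be the flat spanned by the sample points on $\ell$. Each of $\Gamma$ and $\ell\setminus\Gamma$ contains at most $b/(2P^2)$ remaining points.
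\end{proof}

\subsection{Bounding the false positives}

For a set $X$ of $b$ random points, about $b/P$ of them would satisfy $\bar p\perp\bar\ell$. For arbitrary points, \eqref{eq:div} gives this only up to a factor of $L^{3k}$, which is far more than the factor $F$ that we hope to gain. We recover the bound $\OO(b/P)$ by discounting the points and queries that are easy for other reasons.

Let $\eta=1/(4d)$, and define the \emph{density} of $p\in X$ as
\[
f(p)=|\Omega|\cdot\frac{|\{p'\in X:\bar p'=\bar p\}|}{|X|}.
\]

\begin{lemma}\label{lem:false}
Let $X$ have at most $b$ points, with at most $b/P^2$ on any hyperplane. Given $X$ and the primes, we can compute in $\OO(bP^d)$ time a function $g:\Omega\to[1,\infty)$ with $\sum_hg(h)=O(|\Omega|)$ and the following property. For every fixed query hyperplane $\ell$, the quantity
\[
\Psi=\frac Pb\,g(\bar\ell)^{-\eta}\sum_{p\in X:\ \bar p\perp\bar\ell}f(p)^{-\eta}
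\]
has expectation $O(k)$ over the choice of $q_1,\ldots,q_k$.
\end{lemma}
\begin{proof}
An \emph{$r$-class} is a maximal subset of $X$ whose points have the same residues modulo $q_1,\ldots,q_r$. Let $n_r(p)$ be the size of the $r$-class of $p$, and put
\[
f_r(p)=N_r\,\frac{n_r(p)}{n_{r-1}(p)},\qquad
w_r(p)=\prod_{i\le r}\frac{N_i}{H_i}\,f_i(p)^{-\eta}.
\]
Note that $f=f_1\cdots f_k$. For $h\in\Omega$, say that $p$ \emph{survives $r$ tests} if $\bar p_i\perp h_i$ for all $i\le r$. Let $W_r(h)$ be the sum of $w_r(p)$ over these points. It depends only on the first $r$ primes and on $h_1,\ldots,h_r$. Let $\tau=L^{16d}$, so that $\tau^\eta=L^4$.

\emph{Defining $g$.}
Fix the primes and $h_1,\ldots,h_{r-1}$, and suppose that $W_{r-1}>0$. The survivors of $r-1$ tests form a union of $(r-1)$-classes, and $w_{r-1}$ is constant on each. For such a class $A$, let $\alpha_A$ be its share of $W_{r-1}$, so that $\sum_A\alpha_A=1$. For $u\in\Omega_r$, define
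\[
f_{A,u}=N_r\,\frac{|\{p\in A:\bar p_r=u\}|}{|A|},\qquad
\phi(u)=\sum_{A:\ f_{A,u}\le\tau}\alpha_Af_{A,u}^{1-\eta},\qquad
\mu(h_r)=\frac1{H_r}\sum_{u\perp h_r}\phi(u).
\]
The points of $A$ with residue $u$ have total $w_r$-weight $\alpha_AW_{r-1}f_{A,u}^{1-\eta}/H_r$. Hence the points with $f_r(p)\le\tau$ contribute exactly $\mu(h_r)W_{r-1}$ to $W_r$.

We have $0\le\phi\le\tau$, and so $\mu\le\tau$. Each $f_{A,u}$ averages to $1$ over $u$, so $\phi$ averages to at most $1$ by concavity. Now let $h_r$ be uniform in $\Omega_r$. Each event $u\perp h_r$ has probability $H_r/N_r$. Two such events are negatively correlated, because $(q_r^{d-1}-1)(q_r^{d+1}-1)\le(q_r^d-1)^2$. So $\mu(h_r)$ has mean at most $1$ and variance at most $\tau^2/H_r\le\tau^2/q^2$. By Chebyshev's inequality, it exceeds $1+1/L$ with probability at most $L^2\tau^2/q^2$.

We evaluate $\mu$ approximately, by a fixed deterministic rule, and mark some values $h_r$ as \emph{exceptional}: all those with $\mu(h_r)>1+2/L$, and none with $\mu(h_r)\le1+1/L$. If $W_{r-1}=0$, no value is exceptional. Let $g_r(h)=\tau^{1/\eta}$ if $h_r$ is exceptional, and $g_r(h)=1$ otherwise. The average of $g_r$ over $h_r$ is at most
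\[
1+L^2\tau^{2+1/\eta}/q^2\ \le\ 1+L^{2+32d+64d^2-80d^2}\ \le\ 1+1/L .
\]
Therefore $g=g_1\cdots g_k$ has average at most $(1+1/L)^k=O(1)$ over $\Omega$. It can be computed with one pass over $X$ for each prefix $(h_1,\ldots,h_r)$.

\emph{Bounding $\Psi$.}
Fix $\ell$, let $h=\bar\ell$, and put $\Phi_r=W_r(h)\prod_{i\le r}g_i(h)^{-\eta}$. Condition on $q_1,\ldots,q_{r-1}$. We bound three contributions to $g_r^{-\eta}W_r$.
\begin{itemize}
\item The points with $f_r(p)\le\tau$ contribute $g_r^{-\eta}\mu(h_r)W_{r-1}\le(1+2/L)W_{r-1}$, whether or not $h_r$ is exceptional.
\item A point off $\ell$ with $f_r(p)>\tau$ contributes at most $2q\tau^{-\eta}w_{r-1}(p)$. It does so only if it survives $r-1$ tests and $q_r$ divides $\ip p\ell$. By \eqref{eq:div}, the expected total is at most $2L^3\tau^{-\eta}W_{r-1}=(2/L)W_{r-1}$.
\item For the points on $\ell$, write $f_{\le r}=f_1\cdots f_r$. Summing class by class shows that $\sum_{p\in X}1/f_{\le r}(p)\le|X|$. By concavity, $\sum_{p\in X}f_{\le r}(p)^{-2\eta}\le|X|\le b$. The Cauchy--Schwarz inequality now gives
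\[
\sum_{p\in X\cap\ell}w_r(p)\ \le\ O(P)\sum_{p\in X\cap\ell}f_{\le r}(p)^{-\eta}\ \le\ O(P)\sqrt{b/P^2}\,\sqrt b\ =\ O(b).
\]
\end{itemize}
Thus $\E[\Phi_r]\le(1+4/L)\,\E[\Phi_{r-1}]+O(b)$. Since $\Phi_0\le b$ and $k\le L$, we get $\E[\Phi_k]=O(kb)$. Finally, $N_i/H_i\ge q$ for every $i$, so $\Psi\le\Phi_k/b$.
\end{proof}

\subsection{Storing a batch of point sets}

We can now store $F$ unrelated point sets more cheaply together than the classical structure stores them apart. Let
\[
G=F^{1/(3d^2)},\qquad Q=(P^2/B)^{d-1},\qquad s=\left(\frac b{QG}\right)^d .
\]
With space $s$ for a set of $b$ points, the classical structure has query time $\OO(QG)$.

\begin{lemma}\label{lem:batch}
Let $P^{2d^2}\le b\le n$. Any $F$ sets of at most $b$ weighted points each can be preprocessed in $\OO(Fs)$ space and expected time, so that a hyperplane query on a specified set takes $\OO(Q\sqrt G)$ expected time.
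\end{lemma}
\begin{proof}
We have $P^2\le P^{d-1}\le Q$ and $QG\le P^{2d}$, and hence
\[
s\ \ge\ b^{d-1}\ \ge\ bP^{2d}.
\]
Let $K=G^{2d}$ and $M=Kb/(QP^2)$. Besides $q_1,\ldots,q_k$, draw independent uniformly random primes $\pi\in[P,2P]$ and $\pi'\in[M,2M]$. All the sets use the same primes. Assign a different $S\in\FF$ to each set. We describe the construction for one set.

\emph{Preprocessing.}
Apply Observation~\ref{obs:rich}. Store each removed subset, of size $a$ say, in a $(d-1)$-dimensional classical structure with space $a^{d-1}$. Together these use $\OO(b^{d-1})=\OO(s)$ space and $\OO(P^2)=\OO(Q)$ query time. We may assume that the sample is good: a bad sample affects only the query time, and is too unlikely to affect its expectation.

Let $X$ be the remaining set, and compute $f$ and $g$ by Lemma~\ref{lem:false}. Call $p\in X$ \emph{light} if $f(p)\le K$. We build four things.
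\begin{enumerate}
\item For each $y\in\Omega$, the points with $\bar p=y$ have a common density $\gamma$. Store them in a classical structure with space $s\gamma/|\Omega|$.
\item For each $h\in\Omega$ with $g(h)>K$, store $X^h=\{p\in X:\bar p\perp h,\ f(p)\le g(h)\}$ in a classical structure with space $s\,g(h)/|\Omega|$.
\item For $z\in\Omega$ and $u\in\PP_\pi$, the \emph{bucket} $(z,u)$ consists of the light points $p$ with $\bar p\to_Sz$ and with residue $u$ modulo $\pi$. Store it in a classical structure with space $\rho$ per point, where $\rho=s/(bB^{d-1})$.
\item Give each point the extended weight $\sigma(p)=(\mathrm{weight}(p),\,pp^\top)$. For $u\in\PP_\pi$ and $v\in\PP_{\pi'}$, let $x_{S,(u,v)}(y)$ be the sum of $\sigma(p)$ over the light points with $\bar p=y$, with residue $u$ modulo $\pi$, and with residue orthogonal to $v$ modulo $\pi'$. Store these functions, for all $F$ sets together, by Lemma~\ref{lem:super}.
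\end{enumerate}
Since $s\ge bP^{2d}$, every classical structure has at least as much space as points. Items 1 and 2 take $\OO(s)$ space and time per set, because the densities of the classes sum to $|\Omega|$ and $\sum_hg(h)=O(|\Omega|)$. So does item~3, because each point lies in $O(B^{d-1})$ buckets.

In item 4 there are $R=\Theta((PM)^d)$ indices $(u,v)$. The functions for one set have $O(bM^{d-1})$ nonzero values in total, which can be listed in $\OO(bM^{d-1})$ time. Lemma~\ref{lem:super} applies, because
\[
RP^d/B^{d-1}=\Theta(QP^2M^d)=\Theta(KbM^{d-1}).
\]
As $F^{1/C}\le\sqrt G$, the cost of item 4 for the whole batch is
\[
\OO\big((P^2M)^d\sqrt G\big)=\OO\big(G^{2d^2+d+1/2}\,s\big)=\OO(Fs).
\]

\emph{Query.}
Let $h=\bar\ell$ and $t=\max\{K,g(h)\}$. Every point on $\ell$ satisfies $\bar p\perp h$. We treat the points of density greater than $t$ and those of density at most $t$ separately. By the definition of $\Psi$,
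\begin{equation}\label{eq:psi}
\sum_{\bar p\perp h}f(p)^{-\eta}\le t^\eta\,\Psi\,\frac bP,
\qquad\text{and so}\qquad
|\{p:\bar p\perp h,\ f(p)\le t\}|\le t^{2\eta}\,\Psi\,\frac bP .
\end{equation}
Note also that $t^{2\eta-1/d}=t^{-1/(2d)}\le1/G$, and that a classical structure on $a$ points with space $s\gamma/|\Omega|$ has query time
\begin{equation}\label{eq:cost}
\OO\left(1+\frac{PQG}{b}\cdot\frac a{\gamma^{1/d}}\right).
\end{equation}

For the points of density greater than $t$, we query item 1 for every $y\perp h$ whose density exceeds $t$. There are $O(P^{d-1})$ elements $y\perp h$. By \eqref{eq:cost} and \eqref{eq:psi}, the time is
\[
\OO\Big(P^{d-1}+\frac{PQG}b\,t^{\eta-1/d}\sum_{\bar p\perp h}f(p)^{-\eta}\Big)
=\OO\big(Q+QG\,t^{2\eta-1/d}\,\Psi\big)=\OO(Q+Q\Psi).
\]

If $g(h)>K$, we handle the other points with one query to $X^h$. By \eqref{eq:cost} and \eqref{eq:psi}, it takes $\OO(1+QG\,t^{2\eta-1/d}\Psi)=\OO(1+Q\Psi)$ time. By Lemma~\ref{lem:false}, both of these costs are $\OO(Q)$ in expectation.

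If $g(h)\le K$, the other points are exactly the light ones. We \emph{visit} the $O(Q)$ buckets $(z,u)$ with $z\in V_S(h)$ and with $u$ orthogonal to $\ell$ modulo $\pi$. These buckets partition the light points for which $\bar p\perp h$ and $\pi$ divides $\ip p\ell$. Let $v$ be the residue of $\ell$ modulo $\pi'$. For each of the $O(P^{d-1})$ values of $u$, we make the query $(S,(u,v),h)$ to Lemma~\ref{lem:super}. The expected time is $\OO(P^{d-1}VF^{1/C})=\OO(Q\sqrt G)$.

For each visited bucket, this gives the sum $(\omega,\Lambda)$ of $\sigma(p)$ over its points for which $\pi'$ divides $\ip p\ell$. These include all of the bucket's points on $\ell$. Over the same points,
\[
\ell^\top\Lambda\,\ell=\sum_p\ip p\ell^2 .
\]
If this integer is zero, then all of them lie on $\ell$, and $\omega$ is the bucket's answer. Otherwise we call the bucket \emph{dirty} and query its structure from item 3. So the answer is always correct.

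It remains to bound the cost of the dirty buckets. Let $D$ be their number, and let $J$ be the total size of the visited buckets; put $D=J=0$ when $g(h)>K$. When $g(h)\le K$, \eqref{eq:psi} shows that at most $K^{2\eta}\Psi b/P=G\Psi b/P$ light points satisfy $\bar p\perp h$. For each of them that is off $\ell$, the primes $\pi$ and $\pi'$ divide $\ip p\ell$ independently, with probabilities $\OO(1/P)$ and $\OO(1/M)$. At most $b/P^2$ points lie on $\ell$. Hence
\[
\E[J]=\OO(Gb/P^2),\qquad \E[D]=\OO\big(Gb/(P^2M)\big)=\OO(QG^{1-2d}).
\]
A dirty bucket of size $a$ costs $\OO(1+a^{1-1/d}\rho^{-1/d})$. By H\"older's inequality, the total is $\OO(Q+\rho^{-1/d}D^{1/d}J^{1-1/d})$. A second application bounds the expectation of the last term by $(\E[D]\,\E[J]^{d-1}/\rho)^{1/d}$. Finally,
\[
\frac{\E[D]\,\E[J]^{d-1}}{\rho}
=\OO\left(QG^{1-2d}\Big(\frac{Gb}{P^2}\Big)^{d-1}\frac{B^{d-1}(QG)^d}{b^{d-1}}\right)
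=\OO\left(Q^{d+1}\Big(\frac B{P^2}\Big)^{d-1}\right)=\OO(Q^d).
\]
So the dirty buckets cost $\OO(Q)$ in expectation.
\end{proof}

\subsection{The trade-off}

A partition tree supplies the many point sets that Lemma~\ref{lem:batch} needs.

\begin{theorem}\label{thm:main}
For constants $d\ge3$ and $\eps>0$ there is a constant $c>0$ such that the following holds for $n^{1+\eps}\le m\le n^{d-\eps}$. Hyperplane queries on $n$ points in $\R^d$ with weights from a commutative group, where all coordinates and coefficients are integers of magnitude $n^{O(1)}$, can be answered in $O(n^{1-c/\log\log n}/m^{1/d})$ time with $O(m)$ space and expected preprocessing time. The answers are always correct, and the query bound holds both in expectation and w.h.p.
\end{theorem}
\begin{proof}
We may assume that $\eps<1/2$. Choose $b=\lceil(m(QG)^d/n)^{1/(d-1)}\rceil$, so that $(n/b)s=\Theta(m)$. The lower bound on $m$ gives $b\ge n^{\eps/d}\ge P^{2d^2}$. The upper bound on $m$, together with $(QG)^d\le P^{2d^2}\le n^{\eps/d}$, gives $n/b=n^{\Omega(1)}\ge F$.

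Apply Lemma~\ref{lem:tree}. Group the leaves arbitrarily into batches of $F$, padding the last batch with empty sets, and apply Lemma~\ref{lem:batch} to each batch. The space and expected preprocessing time are $\OO((n/b)s)=\OO(m)$. Since $n/m^{1/d}=\Theta((n/b)^{1-1/d}QG)$, the expected query time is
\[
\OO\big((n/b)^{1-1/d}Q\sqrt G\big)=\OO\left(\frac n{m^{1/d}\sqrt G}\right).
\]
For a high-probability bound, build $O(\log n)$ independent copies, interleave their query algorithms, and use Markov's inequality.

To make the space $O(m)$, run the construction with $\eps/2$ in place of $\eps$, and with $m$ divided by a suitable power of $\log n$. The logarithmic factors in the query time are absorbed, because $\sqrt G=n^{\Omega(1/\log\log n)}$.
\end{proof}

There are only $n^{O(1)}$ possible queries, so w.h.p.\ the bound holds for all of them at once.

\begin{corollary}\label{cor:hopcroft}
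For every constant $d\ge3$, the incidences between $n$ points and $n$ hyperplanes in $\R^d$, given by integers of magnitude $n^{O(1)}$, can be counted by a Las Vegas algorithm in $n^{2d/(d+1)-\Omega(1/\log\log n)}$ expected time.
\end{corollary}
\begin{proof}
Let $\lambda=n^{c/\log\log n}$, with $c$ from Theorem~\ref{thm:main} for $\eps=1/4$. Build the data structure with unit weights and $m=n^{2d/(d+1)}/\lambda$, and query every hyperplane. The expected time is
\[
O\big(m+n^2/(\lambda m^{1/d})\big)=O\big(n^{2d/(d+1)}/\lambda^{1-1/d}\big).\qedhere
\]
\end{proof}

\paragraph{Remark.}
Our saving is $2^{\Theta(k)}$, and a modulus of size $n^{O(1)}$ has only $O(\log n/\log\log n)$ distinct prime factors. This is why the method stops short of a polynomial improvement. In the plane, the proof of Lemma~\ref{lem:super} fails because two distinct lines meet in a single point, which leaves nothing to merge.

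\section{Flat Simplex Range Searching}\label{sec:flat}

A flat simplex is the intersection of a hyperplane with a prism over a simplex in $\R^{d-1}$. Following~\cite{CZ23}, we handle the sides of the prism by range searching in $d-1$ dimensions. That problem has a smaller exponent, so the saving from Theorem~\ref{thm:main} survives.

\begin{theorem}\label{thm:flat}
Theorem~\ref{thm:main} also holds, with a smaller $c>0$, when the query is the convex hull of at most $d$ points with integer coordinates of magnitude $n^{O(1)}$.
\end{theorem}
\begin{proof}
Again assume that $\eps<1/2$. For a query simplex $\Delta$, we can find in constant time a hyperplane $\ell\supseteq\Delta$ with integer coefficients of magnitude $n^{O(1)}$. Project $\R^d$ to $\R^{d-1}$ along the direction $(1,U,\ldots,U^{d-1})$, for a sufficiently large $U=n^{O(1)}$. This projection is injective on the input points and on every such $\ell$. A point lies in $\Delta$ iff it lies on $\ell$ and its projection lies in the projection $\Delta'$ of $\Delta$. The set $\Delta'$ is an intersection of $O(1)$ closed halfspaces.

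Build a tree by applying Theorem~\ref{thm:partition} recursively to the projected points, with a large constant $t$. Stop at nodes with at most $n^{1-\eps/(2d)}$ points. All leaves then have depth $\Theta(\log n)$. Give a node with $a$ points the space budget $m_a=ma/n$. At a leaf, store the original points in a classical structure. At an internal node, store them in the structure of Theorem~\ref{thm:main}; this is allowed, because there $a^{1+\eps}\le m_a\le a^{d-\eps/2}$. The space and expected preprocessing time are $\OO(m)$.

A query starts at the root and examines the children of the current node.
\begin{itemize}
\item At a leaf, we query the classical structure with $\Delta$.
\item At an internal child whose simplex is crossed by a hyperplane bounding $\Delta'$, we recurse.
\item The simplex of any other internal child is inside $\Delta'$ or disjoint from it. In the first case we query the child's structure with $\ell$, and in the second we skip the child.
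\end{itemize}

From a node with $a$ points we recurse into $O(t^{1-1/(d-1)})$ children, each with $O(a/t)$ points. Their sizes, raised to the power $1-1/d$, sum to
\[
O(t^{1/d-1/(d-1)})\,a^{1-1/d}\ \le\ a^{1-1/d}/2
\]
when $t$ is large enough. Since $a/m_a^{1/d}=a^{1-1/d}(n/m)^{1/d}$, the sum of $a/m_a^{1/d}$ over the nodes examined at depth $i$ is $O(2^{-i}n/m^{1/d})$.

An internal node costs $(a/m_a^{1/d})\,n^{-\Omega(1/\log\log n)}$, so the internal nodes together meet the claimed bound. A leaf costs $\OO(a/m_a^{1/d})$. As the leaves have depth $\Omega(\log n)$, they cost only $n^{1-\Omega(1)}/m^{1/d}$ in total. We remove the logarithmic factors from the space bound as in Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AL25} J.~Alman and B.~Li. Kronecker powers, orthogonal vectors, and the asymptotic spectrum. arXiv:2509.14489, 2025.

\bibitem{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

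\bibitem{BK06} Y.~Birk and T.~Kol. Coding on demand by an informed source (ISCOD) for efficient broadcast of different supplemental data to caching clients. \emph{IEEE Trans. Inf. Theory}, 52(6), 2006.

\bibitem{Chan12} T.~M. Chan. Optimal partition trees. \emph{Discrete Comput. Geom.}, 47, 2012.

\bibitem{CZ22} T.~M. Chan and D.~W. Zheng. Hopcroft's problem, log-star shaving, 2D fractional cascading, and decision trees. In \emph{Proc. SODA}, 2022. arXiv:2111.03744.

\bibitem{CZ23} T.~M. Chan and D.~W. Zheng. Simplex range searching revisited: How to shave logs in multi-level data structures. In \emph{Proc. SODA}, 2023. arXiv:2210.10172.

\bibitem{Chazelle93} B.~Chazelle. Cutting hyperplanes for divide-and-conquer. \emph{Discrete Comput. Geom.}, 9, 1993.

\bibitem{CSW92} B.~Chazelle, M.~Sharir, and E.~Welzl. Quasi-optimal upper bounds for simplex range searching and new zone theorems. \emph{Algorithmica}, 8, 1992.

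\bibitem{CW19} L.~Chen and R.~Williams. An equivalence class for orthogonal vectors. In \emph{Proc. SODA}, 2019. arXiv:1811.12017.

\bibitem{CC07} P.~Clifford and R.~Clifford. Simple deterministic wildcard matching. \emph{Inf. Process. Lett.}, 101, 2007.

\bibitem{Erickson00} J.~Erickson. Space-time tradeoffs for emptiness queries. \emph{SIAM J. Comput.}, 29(6), 2000.

\bibitem{HW87} D.~Haussler and E.~Welzl. $\eps$-nets and simplex range queries. \emph{Discrete Comput. Geom.}, 2, 1987.

\bibitem{MN14} M.~A. Maddah-Ali and U.~Niesen. Fundamental limits of caching. \emph{IEEE Trans. Inf. Theory}, 60(5), 2014.

\bibitem{Matousek92} J.~Matou\v sek. Efficient partition trees. \emph{Discrete Comput. Geom.}, 8, 1992.

\bibitem{Matousek93} J.~Matou\v sek. Range searching with efficient hierarchical cuttings. \emph{Discrete Comput. Geom.}, 10, 1993.

\bibitem{SI26} Refuting the Strong SetIntersection Conjecture. Preprint, arXiv:2612.48857.

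\bibitem{WY14} R.~Williams and H.~Yu. Finding orthogonal vectors in discrete structures. In \emph{Proc. SODA}, 2014.

\bibitem{Yates37} F.~Yates. \emph{The Design and Analysis of Factorial Experiments}. Imperial Bureau of Soil Science, 1937.

\end{thebibliography}

\end{document}
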